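# An asymptotic formula for the fifth moment of Hecke L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an unconditional asymptotic formula for the harmonically weighted fifth moment of central values of Hecke $L$-functions of level one, in both the weight and the spectral aspect. We deduce that the unweighted fifth moment over weights $K\le k\le 2K$ has exact order $K^2(\log K)^{10}$.

## 1. Introduction

Let $H_k$ be the Hecke basis of cusp forms of level 1 and weight $k$. Khan [Kh] proved
$$\sum_{K\le k\le 2K}\ \sum_{f\in H_k}L(\tfrac12,f)^5\ll K^{2+2\vartheta+\varepsilon},\tag{1.1}$$
where $\vartheta=7/64$ is the Kim–Sarnak bound towards Selberg's eigenvalue conjecture. To my knowledge this is still the best known result; see the account of Humphries and Khan [HK]. The analogues at prime level $p$, due to Kıral–Young [KY], Blomer–Khan [BK] and Yang [Ya], are upper bounds $O(p^{1+\vartheta+\varepsilon})$. Asymptotic formulae are known for the fourth moment, by Ivić [Iv] for Maass forms and by Kuznetsov for holomorphic forms (see [BF]).

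We remove the factor $K^{2\vartheta}$ from (1.1) and obtain the main term predicted in [KeS, CFKRS].

Let $\mathcal F^+=\bigcup_kH_k$, and let $\mathcal F^-$ be the set of Hecke–Maass cusp forms of level 1. Put $q_f=(k-1)/4\pi$ for $f\in H_k$, and $q_f=|t_f|/2\pi$ for a form of eigenvalue $\frac14+t_f^2$.

**Theorem 1.** *Let $\kappa\in\{+,-\}$ and $h\in C_c^\infty(0,\infty)$. For $K\ge2$ and all integers $r\ge1$,*
$$\sum_{f\in\mathcal F^\kappa}h\Big(\frac{q_f}K\Big)\frac{\lambda_f(r)L(\frac12,f)^5}{L(1,\operatorname{sym}^2f)}=2\int_0^\infty h\Big(\frac qK\Big)\mathcal M_{5,r}(\log q)\,q\,dq+O_h\big(r^2K^2\log^6K\big).$$
*Here $\mathcal M_{5,r}$ is the polynomial defined in §2.1. For $r=1$ it has degree 10 and leading coefficient*
$$c_5=\frac{32}{4725}\prod_p\Big(1-\frac1p\Big)^3\Big(1+\frac3p+\frac1{p^2}\Big).$$

The saving is logarithmic, so the theorem confirms the top four coefficients of the predicted polynomial. Since $L(\frac12,f)\ge0$ [KZ, KaS], smooth majorants and minorants give
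$$\sum_{k\le K}\sum_{f\in H_k}\frac{L(\frac12,f)^5}{L(1,\operatorname{sym}^2f)}\sim\frac{c_5}{16\pi^2}K^2\log^{10}K,\qquad \sum_{\substack{f\in\mathcal F^-\\ |t_f|\le T}}\frac{L(\frac12,f)^5}{L(1,\operatorname{sym}^2f)}\sim\frac{c_5}{4\pi^2}T^2\log^{10}T.$$

**Theorem 2.** *For large $K$,*
$$\sum_{K\le k\le 2K}\ \sum_{f\in H_k}L(\tfrac12,f)^5\asymp K^2(\log K)^{10}.$$

**Method.** The fourth moment twisted by $\lambda_f(\ell)$ equals a main term plus a fourth moment of level $\ell$. This reciprocity is due to Kuznetsov and Motohashi [Mo2] for $\ell=1$, and twisted versions appear in [KY, BK, Ya]. We prove the version we need in §4. Two further ingredients give the asymptotic formula.

1. We bound the dual moment by $\log^6$ times its natural size, on average over $\ell$, by estimating areas of intersections of horoballs (§3).
2. For $\kappa=-$, all exceptional eigenvalues enter the dual moment with the same sign. The functional equation of the fifth $L$-function exchanges large and small levels $\ell$, and induction then shows that the exceptional spectrum is harmless (§5). This adapts the level-switching idea of Deshouillers and Iwaniec [DI, Theorem 6].

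**Notation.** We write $\hat\phi(z)=\int_0^\infty\phi(x)x^{z-1}dx$ and $\tau_\nu(n)=\sum_{ab=|n|}(a/b)^\nu$. The constant $A$ is arbitrarily large, and $C$ may change between occurrences. We use the convexity bound and the standard estimates $\lambda_f(n)\ll n^{1/3}$ and $L(1,\operatorname{sym}^2f)^{\pm1}\ll q_f^\varepsilon$.

## 2. Preliminaries

### 2.1. The main terms

Let $\lambda(n)$ be symbols that multiply by the Hecke relations. Let $\mathrm{ST}$ be the linear functional with $\mathrm{ST}[\lambda(n)]=1_{n=1}$; at each prime it is integration against the Sato–Tate measure. For $m\in\{4,5\}$ put
$$Z_r(\alpha_1,\dots,\alpha_m)=\sum_{n_1,\dots,n_m}\frac{\mathrm{ST}[\lambda(r)\lambda(n_1)\cdots\lambda(n_m)]}{n_1^{1/2+\alpha_1}\cdots n_m^{1/2+\alpha_m}}=A_r(\alpha)\prod_{i<j}\zeta(1+\alpha_i+\alpha_j).$$
Expanding the Euler product shows that $A_r$ is symmetric and holomorphic for $\Re\alpha_i>-\frac14$, and that
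$$A_r(\alpha)\ll r^{-1/2+\eta+\varepsilon}\qquad(\Re\alpha_i\ge-\eta,\ \ 0\le\eta<\tfrac14).\tag{2.1}$$

For $S\subseteq\{1,\dots,m\}$, let $\alpha_S=\sum_{i\in S}\alpha_i$, and let $\alpha^S$ be $\alpha$ with the coordinates in $S$ negated. Consider
$$\sum_SZ_r(\alpha^S)\,e^{x(\alpha_1+\dots+\alpha_m-2\alpha_S)}.\tag{2.2}$$
The poles along $\alpha_i=\pm\alpha_j$ cancel between $S$ and $S\triangle\{i,j\}$. So the parts of (2.2) with $|S|$ odd and with $|S|$ even are each holomorphic at $\alpha=0$. They agree there, because $\alpha_1\mapsto-\alpha_1$ exchanges them. Define $\mathcal M_{m,r}(x)$ to be the value of (2.2) at $\alpha=0$.

Restrict to a generic line through $0$ and take Laurent expansions. This shows that $\mathcal M_{5,r}$ is a polynomial of degree at most 10 with coefficients $O(r^{-1/3})$. Its coefficient of $x^{10}$ is $A_r(0)$ times the Keating–Snaith constant $2^{15}\prod_{j=1}^4j!/(2j)!=32/4725$ [KeS, CFKRS]. The Euler factor of $Z_1$ at $\alpha=0$ is $(1+3p^{-1}+p^{-2})(1-p^{-1})^{-7}$, which gives $c_5$.

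For $m=4$ we write $\alpha=(\mu_1+\nu_1,\ \mu_1-\nu_1,\ \mu_2+\nu_2,\ \mu_2-\nu_2)$. The Hecke relations give
$$Z_\ell(\alpha)=\zeta(1+2\mu_1)\zeta(1+2\mu_2)\sum_{ab=\ell}\sum_{n\ge1}\frac{\tau_{\nu_1}(an)\tau_{\nu_2}(bn)}{(an)^{1/2+\mu_1}(bn)^{1/2+\mu_2}}.\tag{2.3}$$
By Ramanujan's identity this is meromorphic on $\mathbb C^4$.

### 2.2. The Kuznetsov formula

Let $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, and let $B$ be its group of translations. The spectrum $\mathcal S_N$ of $\Gamma_0(N)$, with measure $dg$, consists of:

- an orthonormal basis of Maass cusp forms of weight 0, with spectral parameters $t_g$;
- the Eisenstein series $E_{\mathfrak c}(\cdot,\frac12+it)$, with $t_g=t\in\mathbb R$ and measure $dt/4\pi$;
- for each even $k\ge2$, an orthonormal basis of $y^{k/2}S_k(\Gamma_0(N))$ and its complex conjugate. For these we put $t_g=k$.

A form is *exceptional* if $t_g=i\theta_g$ with $\theta_g>0$. Selberg proved $\theta_g\le\frac14$.

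At a cusp $\mathfrak a$ with scaling matrix $\sigma_{\mathfrak a}$, write the nonconstant part of $g$ as
$$\sum_{n\ne0}\rho_{g\mathfrak a}(n)|n|^{-1/2}W_g(|n|y)e(nx).$$
In weight 0 we put
$$W_g(y)=\sqrt{y\cosh\pi t_g}\,K_{it_g}(2\pi y),\qquad J_g^\pm(u)=\frac{\Gamma(\frac u2+it_g)\Gamma(\frac u2-it_g)}{2(2\pi)^u}\times\begin{cases}\cos\frac{\pi u}2&(+),\\ \cosh\pi t_g&(-).\end{cases}$$
In weight $\pm k$ we put
$$W_g(y)=\frac{\sqrt\pi\,(4\pi y)^{k/2}e^{-2\pi y}}{2\sqrt{\Gamma(k)}},\qquad J_g^+(u)=\frac{\pi i^k\,\Gamma(\frac{k-1+u}2)}{2(2\pi)^u\,\Gamma(\frac{k+1-u}2)},\qquad J_g^-=0.$$

Let $c(\omega)\ge0$ denote the lower left entry of $\omega$. Suppose that $x^j\Phi^{(j)}(x)\ll_j\min(x,1/x)^{10}$ for all $j$. Kuznetsov's formula ([DI, Theorem 1], [Iw, Chapter 9]), with the Bessel kernels written as Mellin integrals, states that for $mn\neq0$
$$\sum_{\substack{\omega\in B\backslash\sigma_{\mathfrak a}^{-1}\Gamma_0(N)\sigma_{\mathfrak b}/B\\c(\omega)>0}}\frac{e(m\,\omega\infty-n\,\omega^{-1}\infty)}{c(\omega)}\Phi\Big(\frac{\sqrt{|mn|}}{c(\omega)}\Big)=\int_{\mathcal S_N}\overline{\rho_{g\mathfrak a}(m)}\rho_{g\mathfrak b}(n)\,\Phi^{\operatorname{sgn}(mn)}(g)\,dg,\tag{2.4}$$
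where
$$\Phi^\pm(g)=\frac1{2\pi i}\int_{(3/4)}\hat\Phi(-u)J^\pm_g(u)\,du.$$
On fixed vertical lines away from poles, Stirling's formula gives
$$J_g^\pm(u)\ll(1+|u|)^C(1+|t_g|)^{\Re u-1}.\tag{2.5}$$
By [DI, Theorem 2],
$$\int_{|t_g|\le T}|\rho_{g\mathfrak a}(n)|^2dg\ll T^2+|n|^{1+\varepsilon}.\tag{2.6}$$

### 2.3. Level one

For $N=1$ take a Hecke basis, and let $\epsilon_f$ be the root number. For cusp forms, $|\rho_f(1)|^2=2/L(1,\operatorname{sym}^2f)$. The Eisenstein series have
$$|\rho_f(1)|^2=4|\zeta(1+2it)|^{-2},\qquad L(s,f)=\zeta(s+it)\zeta(s-it),\qquad\epsilon_f=1.$$
In weight 0 we have $\rho_f(-n)=\epsilon_f\rho_f(n)$. Write
$$\langle X_f\rangle^\kappa=\int X_f\,\frac{|\rho_f(1)|^2}{4q_f}\,df,$$
where $f$ runs over $\mathcal F^\kappa$, together with the Eisenstein series if $\kappa=-$.

For bounded imaginary $s$, the spectral large sieve gives the standard bound
$$\langle 1_{q_f\asymp K}|L(\tfrac12+s,f)|^4\rangle^\kappa\ll K^{1+\varepsilon}.\tag{2.7}$$
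For $0\le\Re s\le\frac1{10}$ and $q_f\ge1$, the functional equation reads
$$L(\tfrac12-s,f)=\epsilon_fq_f^{2s}\big(1+O((1+|s|)^C/q_f)\big)L(\tfrac12+s,f).\tag{2.8}$$

From now on $\phi(x)=\psi(x/K)$, where $K$ is large and $\psi$ lies in a fixed bounded subset of $C_c^\infty(0,\infty)$.

**Lemma 3.** *Both $\epsilon_f\phi^+(f)$ for holomorphic $f$, and $\phi^-(f)$ for $f$ of weight 0, equal*
$$\frac{\phi(q_f)}{4q_f}+O\big(K^{-2}(1+q_f/K)^{-A}\big).$$
*In weight 0 we also have $\phi^+(f)\ll(K+q_f)^{-A}$. The weight 0 transforms $\phi^\pm$ are entire in $t_f$ and are $O(K^{-A})$ for bounded complex $t_f$.*

*Proof.* Let $q_f\ge1$. On fixed vertical lines away from poles, Stirling's formula shows that the kernels $\epsilon_fJ_f^+(u)$ and $J_f^-(u)$ in the first assertion equal
$$\tfrac14q_f^{u-1}\big(1+O((1+|u|)^C/q_f)\big).$$
Move the contour far to the right if $q_f\le K$, and far to the left otherwise. Any residues are negligible, by the decay of $\hat\psi$. Mellin inversion gives the first assertion.

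For the remaining assertions move the contour to the right, and note that in weight 0 the kernel $J_f^+(u)$ is exponentially small in $t_f$ for $|\Im u|\le|t_f|$. ∎

## 3. Rankin–Selberg series of level N

### 3.1. Cusps and double cosets

Let $\delta\in\mathrm{PSL}_2(\mathbb R)$ be the map $z\mapsto Nz$, and let $\Delta_N=\Gamma\delta\Gamma$. This is the set of primitive integer matrices of determinant $N$, divided by $\sqrt N$. We have $\Gamma_0(N)=\Gamma\cap\delta^{-1}\Gamma\delta$.

For each cusp $\mathfrak a$, choose maps $u_{\mathfrak a}z=w_{\mathfrak a}z+\xi_{\mathfrak a}$ and $u'_{\mathfrak a}z=w'_{\mathfrak a}z+\xi'_{\mathfrak a}$ with
$$\sigma_{\mathfrak a}\in\Gamma u_{\mathfrak a},\qquad\delta\sigma_{\mathfrak a}\in\Gamma u'_{\mathfrak a}.$$
For $d\mid N$ and $e=(d,N/d)$, there are at most $e$ cusps of denominator $d$. They have $w_{\mathfrak a}=N/(de)$ and $w'_{\mathfrak a}=d/e$. Hence
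$$\sum_{\mathfrak a}w_{\mathfrak a}w'_{\mathfrak a}\le N\tau(N).\tag{3.1}$$

There is a bijection
$$\bigsqcup_{\mathfrak a,\mathfrak b}B\backslash\sigma_{\mathfrak a}^{-1}\Gamma_0(N)\sigma_{\mathfrak b}/B\longrightarrow B\backslash\Delta_N/B,\qquad\omega\mapsto u'_{\mathfrak a}\omega u_{\mathfrak b}^{-1}.\tag{3.2}$$
Indeed, both sides parametrize the $\Gamma_0(N)$-orbits on $\mathbb P^1(\mathbb Q)^2$, through the compatible maps
$$\sigma_{\mathfrak a}^{-1}\gamma\sigma_{\mathfrak b}\mapsto(\mathfrak a,\gamma\mathfrak b),\qquad\gamma_1^{-1}\delta\gamma_2\mapsto(\delta^{-1}\gamma_1\infty,\gamma_2\infty).$$

### 3.2. The series

Let $\mathcal U=\{(\mu,\nu):\Re\mu>-\frac1{20},\ |\nu|<\frac1{20}\}$. For $g\in\mathcal S_N$ and $(\mu,\nu)\in\mathcal U$ with $\Re\mu>9$, define
$$P_g^\pm(\mu,\nu)=\zeta(1+2\mu)\sum_{\mathfrak a}\frac{(w'_{\mathfrak a})^{1/2+\mu}}{w_{\mathfrak a}^{\mu}}\sum_{n\ge1}\frac{\tau_\nu(n)\,e(\pm n\xi_{\mathfrak a})\,\overline{\rho_{g\mathfrak a}(\pm nw_{\mathfrak a})}}{n^{1/2+\mu}}.$$
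Define $Q_g^\pm(\mu,\nu)$ by exchanging the primed and unprimed quantities. When the arguments are omitted, we mean the value of the continuation at $(0,0)$.

**Proposition 4.** *The following hold for $P_g^\pm$, and likewise for $Q_g^\pm$.*

*(a) For cuspidal $g$, the function $(\mu-\frac12)P_g^\pm(\mu,\nu)$ is holomorphic on $\mathcal U$.*

*(b) For $g=E_{\mathfrak c}(\cdot,\frac12+it)$, the function $(\mu-\frac12)\sqrt{\cosh\pi t}\,P_g^\pm(\mu,\nu)$ is meromorphic in $(t,\mu,\nu)\in\mathbb C\times\mathcal U$. Near real $t$ it has at most simple poles, along the four hyperplanes $\frac12\pm it=\mu\pm\nu$. Its polar parts there are the same for $P^+$ and $P^-$.*

*(c) Locally uniformly on $\mathcal U\setminus\{\mu=\frac12\}$, there are $T_0$ and $C$ with $\int_{T_0\le|t_g|\le T}|P_g^\pm(\mu,\nu)|^2dg\ll_NT^C$.*

*(d) Uniformly in $N,T\ge1$,*
$$\int_{|t_g|\le T}|P_g^\pm|^2dg\ll T^C\,\mathfrak B(N),\qquad\mathfrak B(N):=\sigma(N)\log^62N+N\tau(N)\log^42N,$$
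*where $\sigma(N)$ is the sum of the divisors of $N$.*

*(e) If $g$ is exceptional, then $Q_g^\pm=P_g^\mp$.*

*Proof.* We use test vectors with compact support in the Kirillov model, as in Michel–Venkatesh [MV], and truncation, as in Zagier [Za].

**Step 1: Eisenstein series of weight $2j$.** For $j\in\mathbb Z$ let
$$E_j(z,\nu)=\zeta(1+2\nu)\sum_{\gamma\in B\backslash\Gamma}(\Im\gamma z)^{1/2+\nu}\Big(\frac{c\bar z+d}{cz+d}\Big)^j,\qquad v_j(x)=(1+x^2)^{-1/2-\nu}\Big(\frac{x-i}{x+i}\Big)^j.$$
Write $\tilde v(y)=\int v(x)e(-xy)dx$. Poisson summation gives
$$E_j(z,\nu)=c_j(y,\nu)+\sum_{m\ne0}\frac{\tau_\nu(m)}{\sqrt{|m|}}\,|my|^{1/2-\nu}\,\tilde v_j(my)\,e(mx),$$
where
$$c_j(y,\nu)=\zeta(1+2\nu)y^{\frac12+\nu}+\zeta(2\nu)\tilde v_j(0)y^{\frac12-\nu},\qquad\tilde v_j(0)=\frac{(-1)^j\pi2^{1-2\nu}\Gamma(2\nu)}{\Gamma(\frac12+\nu+j)\Gamma(\frac12+\nu-j)}.$$
For $\Re\nu>-\frac1{20}$ and $\nu\ne\frac12$, the term $c_j$ is holomorphic in $\nu$ and polynomially bounded in $j$. Integration by parts gives
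$$E_j-c_j\ll(1+|j|)^{C(A)}y^{-A}\qquad(y\ge\tfrac12).$$
In particular, with $\operatorname{ht}z=\max_{\gamma\in\Gamma}\Im\gamma z$,
$$E_j(z,0)\ll(1+|j|)^C(\operatorname{ht}z)^{1/2}\log(2\operatorname{ht}z).\tag{3.3}$$

**Step 2: the test vector.** Let $T$ be large. Take a smooth $\chi\ge0$ that equals 1 on $[T^{-2},T^2]$, is supported in $[\frac12T^{-2},2T^2]$, and satisfies $y^j\chi^{(j)}(y)\ll_j1$. We claim that
$$I_g:=\int_0^\infty\chi(y)W_g(y)y^{1/2}dy\gg1\qquad(|t_g|\le T).\tag{3.4}$$
Without $\chi$, the integral equals $\sqrt{\cosh\pi t_g}\,\Gamma(1+\frac{it_g}2)\Gamma(1-\frac{it_g}2)/4\pi^2\gg1$ in weight 0, and is $\asymp k^{5/4}$ in weight $\pm k$. Also $\int W_g(y)^2y^{a-1}dy\ll T^a$ for $a=0$ and $a=8$. By Cauchy–Schwarz, inserting $\chi$ changes the integral by $O(1/T)$. This proves (3.4).

Fix the sign $\pm$, and let $v$ be the Schwartz function with $\tilde v(y)=|y|^{3/2+\nu-\mu}\chi(\pm y)$. Then $(1+x^2)^{1/2+\nu}v(x)$ is a smooth function of $(x-i)/(x+i)$ on the unit circle, vanishing at 1. Its Fourier series gives
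$$v=\sum_ja_jv_j,\qquad\sum_ja_j=0,\qquad a_j\ll T^{C(A)}(1+|j|)^{-A},$$
with $a_j$ holomorphic in $(\mu,\nu)$. Since $\tilde v(0)=0$, we obtain
$$\sum_ja_jc_j(y,\nu)=0,\qquad\sum_ja_jE_j(z,\nu)=\sum_{m\ge1}\frac{\tau_\nu(m)}{\sqrt m}(my)^{2-\mu}\chi(my)e(\pm mx),\tag{3.5}$$
first for $\Re\nu>0$ and then by continuation.

For $g$ of weight $2n$, where $|2n|\le T$, put
$$F(z)=\sum_ja_jE_{n-j}(Nz,\mu)E_j(z,\nu).$$
Let $\Re\mu>9$. Then $E_{n-j}(Nz,\mu)$ is the sum, over the cusps $\mathfrak a$, of $\zeta(1+2\mu)(w'_{\mathfrak a})^{1/2+\mu}$ times the Eisenstein series of $\Gamma_0(N)$ at $\mathfrak a$. So $F$ is a sum of absolutely convergent Poincaré series, with seeds
$$\zeta(1+2\mu)(w'_{\mathfrak a}y)^{1/2+\mu}\sum_ja_jE_j(u_{\mathfrak a}z,\nu).$$
Unfolding the Petersson inner product and using (3.5) gives
$$(F,g)=I_gP_g^\pm(\mu,\nu).\tag{3.6}$$
For $Q_g^\pm$, exchange the arguments $z$ and $Nz$ in the definition of $F$.

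**Step 3: truncation.** Put
$$F_{\mathfrak a}(y)=\sum_ja_jc_{n-j}(w'_{\mathfrak a}y,\mu)c_j(w_{\mathfrak a}y,\nu).$$
By (3.5), this is a linear combination of $y^{1-\mu+\nu}$ and $y^{1-\mu-\nu}$ when $\nu\neq0$. Hence, for large $\Re\mu$,
$$b_{\mathfrak a}(s):=\int_1^\infty F_{\mathfrak a}(y)y^{s-2}dy=\frac{F'_{\mathfrak a}(1)+(2\mu-s-1)F_{\mathfrak a}(1)}{(\mu-s)^2-\nu^2}.$$
Obtain $F^\flat$ from $F$ by subtracting $F_{\mathfrak a}$ in each of the disjoint cusp zones $\sigma_{\mathfrak a}\{y>1\}$. Then $F^\flat$ decays rapidly at every cusp, for all $(\mu,\nu)\in\mathcal U$ with $\mu\ne\frac12$.

For cuspidal $g$ we have $I_gP_g^\pm(\mu,\nu)=(F^\flat,g)$. For $\bar g=E_{\mathfrak c}(\cdot,s)$, with $s=\frac12-it$, we have
$$I_gP_g^\pm(\mu,\nu)=(F^\flat,g)+b_{\mathfrak c}(s)+\sum_{\mathfrak a}\varphi_{\mathfrak{ca}}(s)\,b_{\mathfrak a}(1-s).\tag{3.7}$$
Here $(\varphi_{\mathfrak{ca}})$ is the scattering matrix, which is unitary for real $t$.

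These formulae give the continuations in (a) and (b). Changing the sign $\pm$ replaces $a_j$ by $a_{-j}$. For $n=0$ this leaves $F_{\mathfrak a}$ unchanged, which proves the last assertion of (b). Part (c) follows from (3.4), Bessel's inequality and unitarity.

**Step 4: proof of (d).** Let $\mu=\nu=0$. The quantities $F_{\mathfrak a}(1)$ and $F'_{\mathfrak a}(1)$, and the values of $F^\flat$ on the zone of $\mathfrak a$, are all $O(T^C\sqrt{w_{\mathfrak a}w'_{\mathfrak a}}\log^22N)$. Each zone has area 1. By (3.1), (3.3), (3.4), (3.7) and Bessel's inequality, it suffices to prove
$$\int\operatorname{ht}(z)\operatorname{ht}(Nz)\log^2(2\operatorname{ht}z)\log^2(2\operatorname{ht}Nz)\,\frac{dx\,dy}{y^2}\ll\mathfrak B(N),\tag{3.8}$$
where the integral is over $\Gamma_0(N)\backslash\mathbb H$ with the zones removed.

Write $\operatorname{ht}z=\Im\gamma z$ and $\operatorname{ht}Nz=\Im\gamma'\delta z$, and put $\eta=\gamma'\delta\gamma^{-1}\in\Delta_N$.

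Suppose $c(\eta)=0$. Then $z$ is equivalent to some $\sigma_{\mathfrak a}(x+iy)$ with $0\le x\le1$ and $y\le1$, and the two heights are $w_{\mathfrak a}y$ and $w'_{\mathfrak a}y$. By (3.1), these points contribute $O(N\tau(N)\log^42N)$.

Now consider the points with $c(\eta)>0$, $\operatorname{ht}z\ge Y_1$ and $\operatorname{ht}Nz\ge Y_2$. By the description of orbits in §3.1, their area is at most
$$\sum_{\substack{\eta\in B\backslash\Delta_N/B\\c(\eta)>0}}\operatorname{area}\{z\in\mathbb H:\Im z\ge Y_1,\ \Im\eta z\ge Y_2\}.$$
Write $c(\eta)=c/\sqrt N$ and $R=\sqrt{N/(Y_1Y_2)}$. The condition $\Im\eta z\ge Y_2$ defines a disc of diameter $N/(c^2Y_2)$ tangent to $\mathbb R$. So the area vanishes for $c>R$, and is $O(R/c)$ otherwise. The number of double cosets with a given $c$ is at most
$$\#\{a,d\bmod c:ad\equiv N\}\le c\,\tau((c,N)).$$
The total area is therefore
$$\ll R\sum_{c\le R}\tau((c,N))\le\frac{\sigma(N)}{Y_1Y_2}.$$
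There are $O(\log^22N)$ dyadic pairs $Y_1,Y_2\ge\frac12$ with $Y_1Y_2\le N$. Each contributes $O(\sigma(N)\log^42N)$ to (3.8). This proves (d).

**Step 5: proof of (e).** Put
$$i_a=\int_0^\infty2\sqrt y\,K_0(2\pi y)W_g(y)y^{a-3/2}dy\qquad(a=0,1).$$
For exceptional $g$ these integrals converge and are positive. Unfold $E_0(Nz,\mu)$ for large $\Re\mu$, and continue to $\mu=0$. This gives
$$\int\bar g\,E_0(Nz,0)E_0(z,0)\,\frac{dx\,dy}{y^2}=i_0(P_g^++P_g^-),$$
$$\int\bar g\;dE_0(Nz,0)\wedge dE_0(z,0)=-2\pi i\cdot i_1(P_g^+-P_g^-).$$
Exchanging the two Eisenstein series gives the same formulae with $Q$ in place of $P$. The first integral is symmetric under this exchange and the second is antisymmetric. Hence $Q_g^\pm=P_g^\mp$. ∎

## 4. The twisted fourth moment

Let $\mathcal E_\ell$ be the disjoint union of the sets of exceptional forms in $\mathcal S_N$, over all $N$ for which $\ell/N$ is the square of an integer. Put
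$$p_g=|P_g^+|^2+|P_g^-|^2,\qquad\mathcal B(\ell)=\frac1\ell\sum_{Nd^2=\ell}\mathfrak B(N).$$
Then $\mathcal B(\ell)\gg1$ and
$$\sum_{\ell\le M}\mathcal B(\ell)\ll M\log^62M.\tag{4.1}$$

**Proposition 5.** *Suppose that $\hat\phi(0)=0$ and $\ell\le K^3$. Then*
$$\langle\phi(q_f)\lambda_f(\ell)L(\tfrac12,f)^4\rangle^\kappa=\int_0^\infty\phi(q)\mathcal M_{4,\ell}(\log q)\,dq+\mathcal X^\kappa_\ell(\phi)+O\big(\ell^{1/2}\mathcal B(\ell)+\ell^{-1/2}K^{4/5}\big),$$
*where*
$$\mathcal X_\ell^\kappa(\phi)=\ell^{-1/2}\sum_{g\in\mathcal E_\ell}\ \sum_{u=\pm2\theta_g}c_g^\kappa(u)\frac{\hat\phi(u)}u.$$
*The numbers $c_g^\kappa(u)$ do not depend on $\phi$. They satisfy $|c_g^+(u)|\ll p_g$ and $0\le c_g^-(u)\asymp p_g$, with absolute constants.*

*Proof.* The hypothesis $\hat\phi(0)=0$ is used only in Step 5. Write $\alpha$ as in (2.3). Initially let $9<\Re\mu_i<11$ and $|\nu_i|<\frac1{20}$, with the parameters in general position. Define
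$$\mathcal K(\alpha)=\zeta(1+2\mu_1)\zeta(1+2\mu_2)\sum_{m,n,c\ge1}\frac{\tau_{\nu_1}(m)\tau_{\nu_2}(n)}{m^{1/2+\mu_1}n^{1/2+\mu_2}\,c}\,\phi\Big(\frac{\sqrt{mn\ell}}c\Big)\sum_{\substack{a,d\bmod c\\ad\equiv\ell}}e\Big(\frac{am+\kappa dn}c\Big).$$

**Step 1: expansion at level one.** Sorting by $b=(a,c)$, the innermost sum equals
$$\sum_{b\mid(\ell,n,c)}b\,S(m,\kappa\ell n/b^2;c/b).$$
By (2.4) with $N=1$ and the Hecke relations,
$$\mathcal K(\alpha)=\int|\rho_f(1)|^2\,\epsilon_f^{(1-\kappa)/2}\,\lambda_f(\ell)\prod_{i=1}^4L(\tfrac12+\alpha_i,f)\;\phi^\kappa(f)\,df.$$
For small $\alpha$, call this same integral $\mathcal K_1(\alpha)$. It is holomorphic near $0$. The continuation of $\mathcal K$ equals $\mathcal K_1+\mathcal R$, where $\mathcal R$ consists of the residues of the Eisenstein integrand at $\pm it=\frac12-\alpha_i$.

Let $\mathbb T$ be the torus $|\alpha_j|=j/1000$, $1\le j\le4$. By Lemma 3, $\mathcal R\ll K^{-A}$ on $\mathbb T$, and also at each fixed small generic $\alpha$. For small imaginary $\alpha$, Lemma 3 and (2.7) give
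$$\mathcal K_1(\alpha)=\mathcal A(\alpha;\phi)+O(\ell^{1/3}K^\varepsilon),\qquad\mathcal A(\alpha;\phi):=\Big\langle\epsilon_f\phi(q_f)\lambda_f(\ell)\prod_iL(\tfrac12+\alpha_i,f)\Big\rangle^\kappa.\tag{4.2}$$

**Step 2: the dual expansion.** Let $D(s,\nu;x)=\sum_{n\ge1}\tau_\nu(n)e(nx)n^{-s}$ be the Estermann function [Mo1, Lemma 3.7]. Let $\gamma\in\Gamma$ with $c(\gamma)>0$. The only poles of $D(s,\nu;\gamma\infty)$ are at $s=1\pm\nu$, with residues $\zeta(1\pm2\nu)c(\gamma)^{-1\mp2\nu}$. Its functional equation is
$$D(s,\nu;\gamma\infty)=c(\gamma)^{1-2s}\sum_{\epsilon=\pm}G^\epsilon(s,\nu)\,D(1-s,\nu;-\epsilon\gamma^{-1}\infty),\tag{4.3}$$
where
$$G^\pm(s,\nu)=2(2\pi)^{2s-2}\Gamma(1-s+\nu)\Gamma(1-s-\nu)\times\begin{cases}\cos\pi\nu&(+),\\-\cos\pi s&(-).\end{cases}$$

The triples $(c,a,d)$ in $\mathcal K$ parametrize the double cosets in $\bigsqcup_NB\backslash\Delta_N/B$ with positive lower left entry, where $\ell/N$ runs over squares. Put $s_i=\frac12+\mu_i+\frac z2$. By Mellin inversion,
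$$\mathcal K(\alpha)=\frac{\zeta(1+2\mu_1)\zeta(1+2\mu_2)}{\sqrt\ell}\int_{(-10)}\hat\phi(z)\sum_{N,\eta}c(\eta)^{z-1}D(s_1,\nu_1;\eta\infty)\,D(s_2,\nu_2;-\kappa\eta^{-1}\infty)\,\frac{dz}{2\pi i}.$$
Move the contour to $\Re z=-25$. The sum over $\eta$ converges absolutely throughout. Indeed, both factors $D$ are bounded for $\Re z\ge-16$, and elsewhere they are $O((c(1+|z|))^{7+\varepsilon})$ away from their poles.

We cross the four poles $z=1-2\alpha_i$. To evaluate the residue at $z=1-2\alpha_2$, suppose first that $\Re\mu_2>\Re\mu_1+1$, and sort by $b=(a,c)$. The sum over $c/b$ is the Dirichlet series of a Ramanujan sum, and the residue equals
$$2\hat\phi(z)\,\zeta(1+2\nu_1)\zeta(1+2\mu_2)\,\ell^{-z/2}\sum_{n\ge1}\frac{\tau_{\nu_2}(n)}{n^{s_2}}\sum_{b\mid(\ell,n)}b^z\sum_{e\mid\ell n/b^2}e^{-2\mu_1}.$$
By (2.3) with $\mu_1$ and $\nu_1$ exchanged, this is $2Z_\ell(\alpha^{\{2\}})\hat\phi(1-2\alpha_2)$. By continuation and symmetry, the four residues add up to
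$$2\sum_{|S|=1}Z_\ell(\alpha^S)\,\hat\phi(1-2\alpha_S).\tag{4.4}$$

In the remaining integral, write $\eta=u'_{\mathfrak a}\omega u_{\mathfrak b}^{-1}$ by (3.2). The elements $\gamma_1=u'_{\mathfrak a}\omega(u'_{\mathfrak b})^{-1}$ and $\gamma_2=u_{\mathfrak a}\omega u_{\mathfrak b}^{-1}$ lie in $\Gamma$. They satisfy $\gamma_1\infty=\eta\infty$ and $\gamma_2^{-1}\infty=\eta^{-1}\infty$. Moreover,
$$\gamma_1^{-1}\infty=w'_{\mathfrak b}\,\omega^{-1}\infty+\xi'_{\mathfrak b},\qquad\gamma_2\infty=w_{\mathfrak a}\,\omega\infty+\xi_{\mathfrak a},$$
$$c(\eta)=\frac{c(\omega)}{\sqrt{w'_{\mathfrak a}w_{\mathfrak b}}},\qquad c(\gamma_1)=\frac{c(\omega)}{\sqrt{w'_{\mathfrak a}w'_{\mathfrak b}}},\qquad c(\gamma_2)=\frac{c(\omega)}{\sqrt{w_{\mathfrak a}w_{\mathfrak b}}}.$$

Apply (4.3) to both factors $D$, and expand the resulting absolutely convergent series. Put $u=z+2\mu_1+2\mu_2$. The term with signs $\epsilon_1,\epsilon_2$ and indices $m,n$ is $G^{\epsilon_1}(s_1,\nu_1)G^{\epsilon_2}(s_2,\nu_2)$ times the product of
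$$\frac{(w'_{\mathfrak a})^{1/2+\mu_1}\,\tau_{\nu_2}(n)\,e(\kappa\epsilon_2n\xi_{\mathfrak a})}{w_{\mathfrak a}^{\mu_1}\,n^{1/2+\mu_1}}\cdot\frac{w_{\mathfrak b}^{1/2+\mu_2}\,\tau_{\nu_1}(m)\,e(-\epsilon_1m\xi'_{\mathfrak b})}{(w'_{\mathfrak b})^{\mu_2}\,m^{1/2+\mu_2}}$$
and
$$\frac{e(\kappa\epsilon_2nw_{\mathfrak a}\,\omega\infty-\epsilon_1mw'_{\mathfrak b}\,\omega^{-1}\infty)}{c(\omega)}\Big(\frac{\sqrt{nw_{\mathfrak a}mw'_{\mathfrak b}}}{c(\omega)}\Big)^u.$$
Now apply (2.4) to the sum over $\omega$, and then sum over $m,n,\mathfrak a,\mathfrak b$. We find that $\mathcal K(\alpha)$ equals (4.4) plus
$$\frac1{\sqrt\ell}\sum_N\sum_{\epsilon_1,\epsilon_2}\int_{\mathcal S_N}P_g^{\kappa\epsilon_2}(\mu_1,\nu_2)\,\overline{Q_g^{\epsilon_1}(\bar\mu_2,\bar\nu_1)}\;H^{\epsilon_1\epsilon_2}(g)\,dg,\tag{4.5}$$
where
$$H^{\epsilon_1\epsilon_2}(g)=\int_{(3/4)}\hat\phi(u-2\mu_1-2\mu_2)\,G^{\epsilon_1}(\tfrac{1+u}2-\mu_2,\nu_1)\,G^{\epsilon_2}(\tfrac{1+u}2-\mu_1,\nu_2)\,J_g^{\kappa\epsilon_1\epsilon_2}(u)\,\frac{du}{2\pi i}.$$

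These weights are holomorphic on $\mathcal U\times\mathcal U$. For large $|t_g|$, move the contour far to the left. The only poles crossed are at $u=\pm2it_g-2j$, $j\geq0$, in weight 0, where $\hat\psi$ is rapidly decaying. By (2.5), the weights decay faster than any power of $|t_g|$. Together with (2.6), this justifies the interchanges leading to (4.5).

**Step 3: continuation of the dual side.** For small $\alpha$, call the expression (4.5) $\mathcal K_2(\alpha)$. By Proposition 4 it is holomorphic near $0$.

Continue (4.5) by decreasing $\Re\mu_1$ and $\Re\mu_2$ along a generic path. By Proposition 4(a)–(c), the only obstruction comes from the Eisenstein spectrum. There the poles $\pm it=\frac12-\beta$ cross the real axis, where
$$\beta\in\{\mu_1+\nu_2,\ \mu_1-\nu_2,\ \mu_2+\nu_1,\ \mu_2-\nu_1\}.$$
Indenting the contour shows that the continuation is $\mathcal K_2$ plus the corresponding residues.

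The residues of $\sum_{\mathfrak c}P^{\epsilon}\overline{Q^{\epsilon'}}$ at these poles do not depend on the signs $\epsilon,\epsilon'$. By Proposition 4(b), they do not depend on the sign of the factor that has the pole. The sum is also unchanged when both signs are reversed: this replaces $F(z)$ by $F(-\bar z)$ in (3.6), and $z\mapsto-\bar z$ permutes the series $E_{\mathfrak c}$.

The weights $H$ are even in $t$. Hence $\beta$ contributes
$$R_\beta(\alpha)\sum_{\epsilon_1,\epsilon_2}H^{\epsilon_1\epsilon_2}\Big|_{2it=1-2\beta},\tag{4.6}$$
where $R_\beta$ is meromorphic and independent of $\phi$.

As $\Re\beta$ decreases from $\frac12$ towards $0$, the pole $u=1-2\beta$ of $J^\pm$ crosses the line $\Re u=\frac34$. For both signs,
$$\operatorname*{Res}_{u=2it}J^\pm(u)=(2\pi)^{-u}\Gamma(u)\cos\tfrac{\pi u}2\,\Big|_{u=2it}.\tag{4.7}$$
Also $(G^++G^-)(s,\nu)=\prod_\pm\zeta(s\pm\nu)/\zeta(1-s\pm\nu)$. The equation $\beta+\mu_1+\mu_2=\alpha_S$ matches the four values of $\beta$ with the four sets $S$ of size 3. So, on $\mathbb T$ and at fixed small generic $\alpha$, (4.6) equals
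$$R_\beta(\alpha)\Big(G_\beta(\alpha)\,\hat\phi(1-2\alpha_S)+O(K^{0.76})\Big),\qquad G_\beta(\alpha)=\frac12\prod_{\substack{i,j\in S\\i<j}}\frac{\zeta(1-\alpha_i-\alpha_j)}{\zeta(\alpha_i+\alpha_j)}.\tag{4.8}$$

**Step 4: identifying the main term.** Fix $\ell$, a nonzero $\psi\ge0$, and a small generic imaginary $\alpha$. Let $K\to\infty$. Then $\mathcal K_2(\alpha)\ll K^{3/4}$, so
$$\mathcal A(\alpha;\phi)=\sum_{|S|\text{ odd}}C_S(\alpha)\,\hat\phi(1-2\alpha_S)+O(K^{0.76}).$$
Here $C_S=2Z_\ell(\alpha^S)$ for $|S|=1$, and $C_S=R_\beta G_\beta$ for $|S|=3$.

For $|S'|=2$, (2.7) and (2.8) give
$$\mathcal A(\alpha;\phi)=\mathcal A(\alpha^{S'};x^{-2\alpha_{S'}}\phi)+O(K^\varepsilon).$$
Comparing coefficients of the distinct powers $K^{1-2\alpha_S}$ yields $C_S(\alpha)=C_{S\triangle S'}(\alpha^{S'})$. Therefore $R_\beta G_\beta=2Z_\ell(\alpha^S)$ for $|S|=3$. This is an identity of meromorphic functions, valid for every $\ell$.

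Return to general $\phi$ and $\ell\le K^3$. On $\mathbb T$ we have $|G_\beta|\asymp1$, so (2.1) gives $R_\beta\ll\ell^{-1/2+1/200}$. Hence on $\mathbb T$,
$$\mathcal K_1(\alpha)-\mathcal K_2(\alpha)-2\sum_{|S|\text{ odd}}Z_\ell(\alpha^S)\,\hat\phi(1-2\alpha_S)\ll\ell^{-1/2}K^{4/5}.$$
By §2.1, the left side is holomorphic on the polydisc enclosed by $\mathbb T$. So the bound also holds at $\alpha=0$. There the last term equals $\int\phi(q)\mathcal M_{4,\ell}(\log q)\,dq$.

**Step 5: the dual side at $\alpha=0$.** Now assume $\hat\phi(0)=0$. Move the contour in $H^{\epsilon_1\epsilon_2}$ to $\Re u=-\frac34$, and much further if $|t_g|$ is large. By (4.7), in weight 0,
$$H^{\epsilon_1\epsilon_2}(g)=\sum_{u=\pm2it_g}\frac{\hat\phi(u)}u\,G(u)\,\big(\sin\tfrac{\pi u}2\big)^{\#\{i:\ \epsilon_i=-\}}+O\big((1+|t_g|)^{-A}\big),$$
where
$$G(u)=4(2\pi)^{u-2}\,\Gamma(1+u)\,\Gamma(\tfrac{1-u}2)^4\cos\tfrac{\pi u}2.$$
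The case $t_g=0$ is understood by continuity. In nonzero weight only the error term occurs.

Since $\hat\psi(0)=0$, the displayed sum is itself $O((1+|t_g|)^{-A})$ for real $t_g$. By Cauchy–Schwarz and Proposition 4(d),
$$\mathcal K_2(0)=\mathcal X_\ell^\kappa(\phi)+O(\ell^{1/2}\mathcal B(\ell)),$$
where, by Proposition 4(e),
$$c_g^\kappa(u)=G(u)\,\big(P_g^\kappa+\sin\tfrac{\pi u}2\,P_g^{-\kappa}\big)\,\overline{\big(P_g^-+\sin\tfrac{\pi u}2\,P_g^+\big)}.$$
For real $|u|\le\frac12$ we have $0<G(u)\asymp1$ and $|\sin\frac{\pi u}2|\le2^{-1/2}$. Choose the exceptional forms to be real-valued. Then $P_g^-=\overline{P_g^+}$, and the claims about $c_g^\pm$ follow.

Finally apply (4.2) at $\alpha=0$. Here $\epsilon_fL(\frac12,f)=L(\frac12,f)$, and $\ell^{1/3}K^\varepsilon\ll\ell^{1/2}+\ell^{-1/2}K^{4/5}$. ∎

## 5. Proof of Theorem 1

Call a smooth function $\Omega$ on $(0,\infty)^2$ *admissible for $h$* if it is supported in $x\ll1$, $y\asymp1$ and satisfies
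$$\Omega(x,y)+\Omega(y^2/x,y)=2h(y),\qquad\int_0^\infty\Omega(x,y)\frac{dy}y=0.$$
Then $\Omega(x,y)=2h(y)$ for small $x$. So the functions $\Omega(x,\cdot)$ form a bounded subset of $C_c^\infty(0,\infty)$.

**Lemma 6.** *Let $\Omega$ be admissible for $h$, and put $\phi_\ell(q)=\Omega(\ell/K,q/K)$. For large $K$ and $r\le K$,*
$$\langle h(q_f/K)\lambda_f(r)L(\tfrac12,f)^5\rangle^\kappa=\int_0^\infty h\Big(\frac qK\Big)\mathcal M_{5,r}(\log q)\,dq+\sum_\ell\sum_{d\mid(\ell,r)}\frac{\mathcal X^\kappa_{\ell r/d^2}(\phi_\ell)}{\sqrt\ell}+O_\Omega(r^2K\log^6K).$$

*Proof.* Put $V_q(x)=\Omega(xq/K,q/K)$. Then $V_q(x)+V_q(1/x)=2h(q/K)$. So $\hat V_q$ is odd and rapidly decaying in vertical strips. Its only possible pole is a simple one at $0$, with residue $2h(q/K)$.

Suppose $\epsilon_f=1$. Shift the integral of $L(\frac12+s,f)q_f^s\hat V_{q_f}(s)$ to $\Re s=-\varepsilon$, and apply (2.8) and the convexity bound. This gives
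$$\sum_\ell\frac{\lambda_f(\ell)}{\sqrt\ell}\phi_\ell(q_f)=h(q_f/K)L(\tfrac12,f)+O(K^{-1/2+\varepsilon}).$$
For Eisenstein series, the poles at $s=\frac12\pm it$ contribute negligibly.

Multiply by $\lambda_f(r)L(\frac12,f)^4$, which vanishes if $\epsilon_f=-1$, and average. By (2.7) the error is $O(rK^{1/2+\varepsilon})$. Now use $\lambda_f(\ell)\lambda_f(r)=\sum_{d\mid(\ell,r)}\lambda_f(\ell r/d^2)$ and Proposition 5. By (4.1), the error terms of that proposition add up to
$$O\big(r^{1/2}\tau(r)\cdot rK\log^6K\big)=O(r^2K\log^6K).$$

The main terms add up to
$$\int_0^\infty\frac1{2\pi i}\int_{(1)}\hat V_q(s)Y_q(s)\,ds\,dq,\qquad Y_q(s)=\sum_{S\subseteq\{1,2,3,4\}}Z_r(\alpha^S,s)\,q^{s+\alpha_1+\dots+\alpha_4-2\alpha_S}\Big|_{\alpha=0}.$$
Move the contour to $\Re s=-\frac1{10}$. By (2.1) and Cauchy's formula on a small torus in $\alpha$, the new integral contributes $O(K^{9/10+\varepsilon})$. The only pole crossed is $s=0$. Since $\hat V_q$ is odd, the residue there equals
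$$\tfrac12\operatorname*{Res}_{s=0}\hat V_q(s)\big(Y_q(s)+Y_q(-s)\big).$$
Now $Y_q(s)+Y_q(-s)$ is the sum (2.2) for $m=5$, at the point $(0,0,0,0,s)$ and with $x=\log q$. So the residue is $h(q/K)\mathcal M_{5,r}(\log q)$. ∎

Taking $h=0$ and $\kappa=-$ gives a weighted density theorem for exceptional eigenvalues.

**Proposition 7.** *For $M\ge1$,*
$$\mathcal N(M):=\sum_{\ell\le M}\frac1\ell\sum_{g\in\mathcal E_\ell}p_g\,M^{2\theta_g}\ll M\log^62M.$$

*Proof.* Fix smooth real functions $a,b$ supported in $[-1,1]$. Take $a\ge0$ with $a\ge1$ on $[-\log2,0]$. Take $b$ odd and nonzero, with $yb(y)\ge0$. For a large constant $X$, define
$$\Omega(e^x,e^y)=a(x-X)b(y)+\Omega_1(x,y),$$
$$\Omega_1(x,y)=-a(2y-x-X)b(y)+\tfrac12\,b\big(\tfrac{x-y}2\big)a(-y-X).$$
The function $\Omega(e^x,e^y)$ changes sign under $x\mapsto2y-x$. Also $\int b=0$, and the substitution $y\mapsto x-2y$ in the second term of $\Omega_1$ shows that $\int\Omega_1(x,y)\,dy=0$. So $\Omega$ is admissible for $h=0$.

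Let $M$ be large in terms of $X$, and put $K=e^{-X}M$. Lemma 6 gives
$$\sum_\ell\frac1\ell\sum_{g\in\mathcal E_\ell}\ \sum_{u=\pm2\theta_g}c_g^-(u)\frac{\hat\phi_\ell(u)}u\ll_XM\log^6M.\tag{5.1}$$

The first term of $\Omega$ contributes to $\hat\phi_\ell(u)/u$ the quantity
$$a\big(\log(\ell/M)\big)\,K^u\int b(y)\frac{\sinh uy}u\,dy.$$
This is nonnegative for both signs of $u$. For $u=2\theta_g$ and $M/2<\ell\le M$, it is $\gg K^{2\theta_g}\ge e^{-X/2}M^{2\theta_g}$.

The function $\Omega_1$ is supported in $|x+X|\le3$ and $-X-1\le y\le1$, and $\int|\Omega_1|\,dy\ll1$. So it involves only $\ell\le M':=e^{3-2X}M$. For $u=\pm2\theta_g$ it contributes
$$K^u\int\Omega_1\big(\log(\ell/K),y\big)\frac{e^{uy}-1}u\,dy\ll XK^{2\theta_g}\le Xe^{X/2}(M')^{2\theta_g}.$$
These implied constants do not depend on $X$.

Since $0\le c_g^-(u)\asymp p_g$, the estimate (5.1) bounds the part of $\mathcal N(M)$ with $\ell>M/2$. The remaining part is at most $\sqrt2\,\mathcal N(M/2)$, because $\theta_g\le\frac14$. Thus
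$$\mathcal N(M)\le\sqrt2\,\mathcal N(M/2)+C_1Xe^X\,\mathcal N(e^{3-2X}M)+O_X(M\log^6M),$$
with $C_1$ independent of $X$. Fix $X$ so large that $2^{-1/2}+C_1Xe^{3-X}<1$. Dividing by $M\log^62M$, the proposition follows by induction on dyadic ranges of $M$. ∎

**Proof of Theorem 1.** Put
$$\mathcal R_h(K)=\sum_{f\in\mathcal F^\kappa}h\Big(\frac{q_f}K\Big)\frac{\lambda_f(r)L(\frac12,f)^5}{2q_fL(1,\operatorname{sym}^2f)}-\int_0^\infty h\Big(\frac qK\Big)\mathcal M_{5,r}(\log q)\,dq.$$
It suffices to prove
$$\mathcal R_h(K)\ll_hr^2K\log^62K\qquad(K\ge1),\tag{5.2}$$
since the theorem follows on replacing $h(y)$ by $2yh(y)$ and multiplying by $K$. For $K\ll r$, the bound (5.2) follows from (2.7) and convexity. So we may assume that $K$ is large and $r\le K$.

Suppose first that $h=\partial^2h_0$, where $h_0\in C_c^\infty(0,\infty)$ and $\partial=y\,d/dy$. Fix a smooth $V$ with $V(x)+V(1/x)=2$ and $V(x)=0$ for $x\ge2$. Put
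$$\Omega(x,y)=h(y)V(x/y)-h_0(y)(\partial^2V)(x/y).$$
This is admissible for $h$; the second condition follows on integrating by parts twice.

We have $\hat\phi_\ell(u)/u\ll K^{|u|}$ for real $|u|\le\frac12$. By Proposition 7, the exceptional terms in Lemma 6 are therefore
$$\ll r^{1/2}\tau(r)\,\mathcal N(CrK)\ll r^2K\log^6K.$$
For $\kappa=-$ we must also remove the Eisenstein series. Heath-Brown's bound $\int_0^T|\zeta(\frac12+it)|^{12}dt\ll T^{2+\varepsilon}$ [HB], the fourth moment of $\zeta$ and Hölder's inequality give
$$\int_0^T|\zeta(\tfrac12+it)|^{10}dt\ll T^{7/4+\varepsilon}.$$
So the Eisenstein series contribute $O(rK^{3/4+\varepsilon})$. This proves (5.2) for $h=\partial^2h_0$.

For general $h$, put $h_2(y)=h(y)-2h(2y)+h(4y)$. Its Mellin transform vanishes to order at least two at $0$. So $h_2=\partial^2h_0$ for some $h_0\in C_c^\infty(0,\infty)$. Moreover,
$$\mathcal R_{h_2}(K)=\mathcal R_h(K)-2\mathcal R_h(K/2)+\mathcal R_h(K/4).$$
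Both $\mathcal R_h(K')$ and $\mathcal R_{h_2}(K')$ are trivially $O(r\sqrt{K'})$ for $0<K'\le1$. Hence
$$\mathcal R_h(K)=\sum_{j\ge0}(j+1)\,\mathcal R_{h_2}(2^{-j}K)\ll r^2K\log^62K.\qquad∎$$

## 6. Proof of Theorem 2

Fix a nonzero $h\ge0$ in $C_c^\infty(0,\infty)$. Let $\mathbb P$ be the probability measure on $\mathcal F^+$ proportional to
$$h(q_f/K)\,\frac{L(\frac12,f)^5}{L(1,\operatorname{sym}^2f)}.$$
By Theorem 1, the normalizing constant is $\asymp K^2\log^{10}K$, and
$$\mathbb E\,\lambda_f(r)\ll r^{-1/3}+r^2(\log K)^{-4}.\tag{6.1}$$
We will show that
$$\mathbb E\,L(1,\operatorname{sym}^2f)^{\pm1}\ll1.\tag{6.2}$$
By Cauchy–Schwarz this gives $\mathbb E\,L(1,\operatorname{sym}^2f)\asymp1$. Theorem 2 then follows by choosing $h$ to majorize, and then to minorize, the range $K\le k\le2K$.

We use the zero density theorem of Thorner and Zaman [TZ]. Consider the cuspidal representations of $\mathrm{GL}_3/\mathbb Q$ with trivial central character and analytic conductor at most $Q$. Their $L$-functions have in total $O((QT)^{C(1-\sigma)+\varepsilon})$ zeros with $\Re s>\sigma\ge\frac12$ and $|\Im s|\le T$, where $C$ is absolute.

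Our symmetric squares are cuspidal, have analytic conductor $O(K^2)$, and are pairwise distinct [Ra]. So there is a fixed $\eta>0$ such that, for all but $O(K^{1/4})$ forms,
$$L(s,\operatorname{sym}^2f)\ne0\qquad(\Re s>1-\eta,\ |\Im s|\le K).$$
By Peng's bound $L(\frac12,f)\ll K^{1/3+\varepsilon}$ [Pe], the excluded forms have probability $O(K^{-1/12+\varepsilon})$. They contribute $o(1)$ to (6.2).

For the other forms we pass to a short Euler product, as in [GS]. The Borel–Carathéodory theorem gives $\log L(s,\operatorname{sym}^2f)\ll\log K$ for $\Re s\ge1-\eta/2$ and $|\Im s|\le K/2$. Consider
$$\frac1{2\pi i}\int_{(1)}\log L(1+s,\operatorname{sym}^2f)\,\Gamma(s)\,(\log K)^{2s/\eta}\,ds,$$
and shift the part with $|\Im s|\le K/2$ to $\Re s=-\eta/2$. With Deligne's bound and Mertens' theorem, this gives
$$\log L(1,\operatorname{sym}^2f)=\sum_{p\le(\log K)^{2/\eta}}\frac{\lambda_f(p^2)}p+O(1)=U_1+O(1),$$
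where
$$U_z=\sum_{z<p\le y}\frac{\lambda_f(p^2)}p,\qquad y=(\log K)^{1/3}.$$

Let $3\le z\le y$. Expand $U_z^2$, bound the diagonal by $|\lambda_f(p^2)|\le3$, and apply (6.1) with $r=p_1^2p_2^2$ to the other terms. We get
$$\mathbb E\,U_z^2\ll\frac1z+\Big(\sum_{p>z}p^{-5/3}\Big)^2+\frac{y^8}{\log^4K}\ll\frac1z.$$
For $z>y$ we have $U_z=0$. Also $|U_1-U_z|\le3\log\log z+O(1)$. By Chebyshev's inequality,
$$\mathbb P\big(e^{|U_1|}>C\log^3z\big)\le\mathbb P(|U_z|>1)\ll\frac1z\qquad(z\ge3).$$
Hence $\mathbb E\,e^{|U_1|}\ll1$, which proves (6.2). ∎
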